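\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbf C}
\newcommand{\bR}{\mathbf R}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Ga}{\mathbf G_a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}
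\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ad}{ad}

\title[Algebraic approximations of iterated fibrations]{Algebraic approximations of compact K\"ahler manifolds built from algebraic varieties and one surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact K\"ahler manifold has an algebraic approximation if it is an iterated fibration whose successive fibers are Moishezon, except possibly for one surface. The dimension, the algebraic codimension and the bimeromorphic model are arbitrary. The statement becomes false if one allows two surfaces or one threefold. As an application, every uniruled compact K\"ahler fourfold has an algebraic approximation.
\end{abstract}
\maketitle

\section{Introduction}

Small deformations of a projective manifold are K\"ahler, but need not be projective. One would like to know which K\"ahler manifolds arise in this way. As in~\cite{Lin17}, an \emph{algebraic approximation} of $X$ is a deformation $\mathcal X\to\Delta$ of $X=\mathcal X_o$ such that $o$ is a limit of points with projective fibers. (Some authors require these points to be dense in $\Delta$. We do not address that refinement.)

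\begin{prob}[Kodaira problem]
Which compact K\"ahler manifolds have an algebraic approximation?
\end{prob}

All surfaces do~\cite{Kod,Buc}, whereas Voisin found counterexamples in each dimension $\ge4$ by blowing up tori~\cite{Voi04}. Following work of Graf~\cite{Graf}, Lin proved that threefolds of Kodaira dimension $0$ or $1$ have algebraic approximations~\cite{Lin17}.

Later positive results are of two kinds. The first concerns well-chosen models: smooth torus fibrations~\cite{Cla}, $K$-trivial varieties~\cite{BGL} and, by recent work of Hacon and Wang, all minimal models~\cite{HW}. Voisin's examples show that these results do not pass to blow-ups. The second kind applies to all K\"ahler manifolds in a bimeromorphic class. Write $a(X)$ for the algebraic dimension.

\begin{thm}[Lin~\cite{Lin3,Lin1}]
A compact K\"ahler manifold $X$ has an algebraic approximation if $\dim X=3$ or if $a(X)=\dim X-1$.
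\end{thm}

The case $a(X)=\dim X-2$ and the case of uniruled fourfolds are both left open in~\cite[\S7]{Lin3}. We prove a result of the second kind with no bound on $\dim X-a(X)$.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold with a tower of meromorphic fibrations
\[X=X_k\dto X_{k-1}\dto\cdots\dto X_0=\{\mathrm{pt}\}.\]
Assume that the very general fiber of each step is Moishezon, with at most one exception, where it is a surface. Then $X$ has an algebraic approximation.
\end{thm}

Towers with two steps already include all manifolds with $a(X)\ge\dim X-2$. Towers without an exceptional step give the following intrinsic statement.

\begin{cor}\label{cor}
A compact K\"ahler manifold without algebraic approximation is covered by positive-dimensional subvarieties of algebraic dimension $0$.
\end{cor}

The hypothesis of Theorem~\ref{main} is sharp. Two surfaces cannot be allowed, since Voisin's fourfold is a blow-up of a product of two $2$-tori. Nor can a threefold.

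\begin{pro}\label{sharp}
There is a compact K\"ahler manifold without algebraic approximation which is fibered over a threefold with projective general fiber.
\end{pro}

Theorem~\ref{main} and a separate study of $\bP^1$-bundles over simple $3$-tori settle the other case left open by Lin.

\begin{thm}\label{four}
Every uniruled compact K\"ahler fourfold has an algebraic approximation.
\end{thm}

Applied to products with $\bP^1$, this also recovers the existence of algebraic approximations for threefolds.

The Hodge structures of a K\"ahler manifold need not be semisimple over $\bQ$. Our main construction deforms $X$ along the unipotent radical of their Mumford--Tate group, by regluing $X$ with flows of vertical vector fields. Such regluings go back to Kodaira and are used in~\cite{Cla,Lin17,Lin1,HW}. On an arbitrary model the available fields have poles. The main point is that those selected by the unipotent radical do not (Proposition~\ref{boundary}).

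Section~\ref{s2} collects general facts. Section~\ref{s3} describes the manifolds in question up to covers and bimeromorphic maps, in the spirit of Campana and Fujiki. They fall into two classes, which are deformed in Sections~\ref{s4} and~\ref{s5}. The statements above are proved in Section~\ref{s6}.

\section{Deformations and fibrations}\label{s2}

\subsection{Terminologies}
A \emph{variety} is a compact irreducible reduced complex space bimeromorphic to a K\"ahler manifold. We pass freely to smooth K\"ahler models. A \emph{fibration} is a dominant meromorphic map with irreducible general fiber, and \emph{its fiber} means a very general one. It is \emph{projective} if it is bimeromorphic over its base to a projective morphism. A subvariety is \emph{horizontal} if it dominates the base. A \emph{cover} is a dominant generically finite meromorphic map. Recall that a K\"ahler Moishezon manifold is projective.

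\begin{lem}\label{descent}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}[i)]
\item If $X$ has arbitrarily small deformations admitting algebraic approximations, then $X$ admits one.
\item Let a finite group $\Gamma$ act on a compact K\"ahler manifold $X'$, and let $\nu:X'/\Gamma\to X$ be a bimeromorphic morphism. An equivariant deformation $X'_t$ induces a deformation $X_t$ of $X$ bimeromorphic to $X'_t/\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
The Kuranishi family is complete at all nearby points, which gives i). For ii), as in~\cite{Lin17}, we have $\nu_*\cO=\cO$ and $R^1\nu_*\cO=0$. Under these conditions every deformation of the source extends to a deformation of $\nu$~\cite[Theorem 2.1]{Ran}.
\end{proof}

\subsection{Known results on fibrations}
We use the following facts.
\begin{enumerate}[(K1)]
\item Relative Douady spaces of varieties have countably many irreducible components, and these are varieties~\cite{Fuj82}. Every fibration has a relative algebraic reduction and a relative Albanese map~\cite{Cam81b,Cam85,Fuj83}.
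\item A fibration with Moishezon fiber is projective if it has a multisection or if its fiber has irregularity $0$. The components of a limit of Moishezon cycles are Moishezon~\cite{Cam81a,Fuj83}.
\item A fibration in surfaces of algebraic dimension $0$ becomes, over a cover of the base, bimeromorphic to a product with a K3 surface or generically a torsor under a constant torus~\cite{Cam06}.
\item A subvariety of a torus is of general type modulo its stabilizer, and a fibration with fiber of general type is projective~\cite{Ueno}. So the fiber of a fibration has surjective Albanese map, unless the fibration factors through a projective one of positive relative dimension.
\item The cohomology of the smooth fibers of a fibration is a variation of Hodge structure polarized over $\bR$. Its monodromy is semisimple and its isotypic components are subvariations. Its invariants form a constant Hodge structure and come from the total space~\cite{Del71,Sch,Del87}.
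\end{enumerate}
In (K5), an integral Hodge class of a very general fiber has constant Hodge norm, hence finite monodromy orbit. Thus subtori and polarizations of the Albanese torus of the fiber are defined over a cover of the base.

\subsection{Towers}
Let $\cT_0$ be the class of varieties having a tower with Moishezon fibers. Let $\cT$ be the class of varieties having a cover with a tower as in Theorem~\ref{main}. Both are stable under covers, by Stein factorization. An exceptional step may be assumed to have a fiber of algebraic dimension $0$, since otherwise it can be refined.

Iterating relative algebraic reductions gives, for any variety $Z$, a fibration $Z\dto Z_\infty$ with $Z_\infty\in\cT_0$ whose fibers have algebraic dimension $0$. We call these the \emph{terminal fibers} of $Z$.

\begin{lem}\label{terminal}
Let $P$ be a variety with $a(P)=0$.
\begin{enumerate}[i)]
\item If $Z$ dominates $P$, so do its terminal fibers.
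\item We have $Z\in\cT_0$ if and only if its terminal fibers are points, if and only if all its subvarieties of algebraic dimension $0$ are points. The class $\cT_0$ is stable under meromorphic images.
\item If $W\in\cT_0$, a subvariety of $P\times W$ dominating $P$ has the form $P\times W'$. A cover of $P\times W$ is dominated by a product of covers.
\end{enumerate}
\end{lem}
\begin{proof}
i) The general fiber of a fibration from $Z$ to a projective variety dominates $P$. Otherwise the preimages of linear sections of a suitable dimension would map to infinitely many divisors of $P$, which contradicts $a(P)=0$. Now iterate.

ii) A terminal fiber of $Z\in\cT_0$ maps to a point at each stage of the tower, so it is a point. By flattening, (K2) and induction on the tower, every subvariety of $Z$ is dominated by a member of $\cT_0$. The remaining assertions follow from i).

iii) The terminal fibers of such a subvariety dominate $P$ and map to points of $W$. This proves the first assertion. Hence a cover of $P\times W$ is \'etale over a product of Zariski open sets, which gives the second.
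\end{proof}

\begin{lem}\label{dichotomy}
Every $X\in\cT$ satisfies one of the following.
\begin{enumerate}[(A)]
\item No cover of $X$ dominates a surface of algebraic dimension $0$.
\item There is a fibration $X\dto S$ onto a surface with $a(S)=0$, with fiber in $\cT_0$.
\end{enumerate}
\end{lem}
\begin{proof}
If (A) fails, some Galois cover $X'$ has both a tower and a fibration onto such a surface $S'$. By Lemma~\ref{terminal} the tower has an exceptional step $X_{j+1}\dto X_j$. The fibers of $X'\dto X_{j+1}$ are in $\cT_0$, and $S'$ has finitely many curves, so these fibers map to points of $S'$. By Lemma~\ref{terminal}.i), $X_{j+1}\dto X_j\times S'$ is a cover. Thus the fibers of $X'\dto S'$ are in $\cT_0$. They are therefore contracted by all Galois conjugates of this map. So the Galois group $\Gamma$ acts on $S'$, and we take $S=S'/\Gamma$.
\end{proof}

\section{Bimeromorphic models}\label{s3}

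A \emph{meromorphic vector bundle} is a coherent sheaf modulo torsion sheaves. A \emph{meromorphic principal $\Gm^r\times\Ga^s$-bundle} is given by $r$ meromorphic line bundles and $s$ extensions of $\cO$ by $\cO$ in this category. In case (A) we let $S$ and $P$ below be points.

\begin{pro}\label{structure}
Let $X\in\cT$. There exist a variety $P$ dominating $S$ with $a(P)=0$, a cover $X'$ of the main component of $X\times_SP$, and fibrations
\[X'\dto Y\dto P\times B,\]
where $X'\dto B$ is the algebraic reduction, with the following properties.
\begin{enumerate}[i)]
\item The fiber $T$ of $Y\dto P\times B$ is a torus, and $Y$ has no proper horizontal subvariety.
\item There are quotients $Y=Y_k\dto\cdots\dto Y_0=P\times B$ whose fibers $A_k,\dots,A_1$ are simple tori. Each $A_j$ is an abelian scheme over a Zariski open subset of $B$, except that in case (A) one of them may be a constant non-algebraic $2$-torus.
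\item $X'$ is bimeromorphic over $Y$ to a meromorphic principal $\Gm^r\times\Ga^s$-bundle whose $s$ additive classes are linearly independent in $H^1(T,\cO)$.
\end{enumerate}
In case (A), these properties persist in all further covers.
\end{pro}

\begin{proof}
To \emph{enlarge} $P$ means to replace it by a variety of algebraic dimension $0$ dominating it. By Lemma~\ref{terminal}.i), any variety dominating $P$ acquires a meromorphic section after an enlargement. Apply this to frame bundles. As a coherent sheaf on $P\times B$ is a quotient of some $V_0\boxtimes\cO_B(-m)$, Lemma~\ref{terminal}.iii) yields:
\begin{itemize}
\item[($*$)] After enlarging $P$, a given meromorphic vector bundle on $P\times B$ is trivial, and a given projective fibration over $P\times B$ is pulled back from $B$.
\end{itemize}
Choose $P$ and $X'$ with $a(X')$ maximal; note that $a(X')\le\dim X-\dim S$. By Lemma~\ref{terminal} we may assume that $X'\dto P\times B$ is a fibration, with fiber $F$. By ($*$) it does not factor through a projective fibration of positive relative dimension. So $F\to\Alb F$ is surjective by (K4), and we may also assume $\dim\Alb F$ maximal. Let $Y$ be the relative Albanese variety. We enlarge $P$ and pass to covers whenever needed.

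\emph{Step 1: $X'$ is projective over $Y$.} Let $Z$ be an intermediate variety, projective over $Y$, of maximal dimension. Suppose $\dim Z<\dim X'$. Restricting the tower to the fibers over $Z$ gives an intermediate fibration $Z'\dto Z$ whose fiber has positive dimension and is Moishezon or, in case (A), a surface of algebraic dimension $0$. If this fiber is regular, then (K2) or (K3) contradicts the choice of $Z$ or (A). Otherwise its Albanese torus has constant moduli over each point of $P\times B$. This follows from (K3), or from the fact that a meromorphic map from $X'$ to a moduli space of abelian varieties factors through $B$. After adding a level structure, its monodromy over each point of $P\times B$ is trivial. Then (K5) contradicts the maximality of $\dim\Alb F$.

\emph{Step 2: proof of i) and ii).} The group $H_1(F,\bQ)$ is filtered by quotients of the $H_1$ of the fibers of the induced tower on $F$. So the simple factors of $T$ are algebraic, with the exception allowed in ii). Together with (K3) and (K5), this gives ii).

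Suppose that $Y$ has a proper horizontal subvariety, with fiberwise stabilizer $T'\subsetneq T$. By (K4) and ($*$), $Y/T'$ has a multisection, and so does a quotient of it with simple fiber. That quotient is projective over $P\times B$ by (K2), or has a cover dominating a non-algebraic simple $2$-torus. Both are excluded.

\emph{Step 3: a meromorphic vector bundle $V$ on $Y_j$ is homogeneous on the fiber $A_j$.} It is locally free there by i). If $A_j$ is abelian, each $y\in Y_j$ defines a bundle $t_y^*V$ on $A_j$. The closure of the corresponding orbit in a Quot scheme is a point of a Chow variety, and it depends meromorphically on $y$. It is therefore a function on $B$. So $V|_{A_j}$ is translation invariant.

If $A_j$ is not algebraic, then $\mathrm{ch}_2(V|_{A_j})=0$. Otherwise integration against $\mathrm{ch}_2(V)$ would split the inclusion of Hodge structures $H^1(Y_{j-1})\subset H^1(Y_j)$, and $Y_j$ would dominate a torus isogenous to $A_j$. Filter $V|_{A_j}$ by stable torsion-free sheaves. Since $\NS(A_j)$ is negative definite, the Bogomolov inequality and its equality case~\cite{BS} show that each has $\mathrm{ch}_2\le0$, with equality only for a flat line bundle. So $V|_{A_j}$ is an iterated extension of flat line bundles. These extensions are exactly the homogeneous bundles, and the simple ones have rank $1$~\cite{Mat}.

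\emph{Step 4: proof of iii).} Embed $X'$ bimeromorphically in some $\bP(V)$ over $Y$. Meromorphic vector bundles on $Y$ form a Tannakian category over $\bC(B)$. After a finite extension of this field, $V$ generates the category of representations of a linear algebraic group $G$~\cite{Del90}. Covers of $Y$ are again torus fibrations by i), so we may assume that $G$ is connected and of minimal dimension. By ($*$), a representation pulled back from $P\times B$ is then trivial. By Step 3, subobjects of an object pulled back from $Y_j$ are pulled back from $Y_j$. We show that $G$ is commutative, extending $\bC(B)$ when necessary.

First, an irreducible representation $V'$ pulled back from $Y_j$ has rank $1$. We argue by induction on $j$. Let $\pi:Y_j\dto Y_{j-1}$ be the projection. The subalgebra $\pi^*\pi_*\End V'$ of $\End V'$ is $G$-stable. It is simple, because $V'$ is irreducible and $G$ is connected. By Step 3, $V'|_{A_j}$ is a sum of copies of a line bundle, so $\End V'$ comes from $Y_{j-1}$. By induction this semisimple representation is a sum of characters. The image of $G$ in $\mathrm{PGL}(V')$ is thus a torus, and $V'$ has rank $1$. Hence $G$ is solvable.

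Next let $L$ be a nontrivial character, and take $j\ge1$ minimal such that $L$ comes from $Y_j$. Then $L|_{A_j}$ is flat and nontrivial, so $H^\bullet(T,L)=0$. Consequently every extension of $\cO$ by $L$ splits, and $G$ is the product of a torus and a unipotent group $G_u$.

Finally, an extension of $\cO$ by $\cO$ which splits on $T$ comes from $P\times B$. So a basis of $H^1(G_u)$ gives independent classes in $H^1(T,\cO)$. As $H^2(T,\cO)=\bigwedge^2H^1(T,\cO)$, the cup product $\bigwedge^2H^1(G_u)\to H^2(G_u)$ is injective. This means that $G_u$ is commutative.

Now $X'$ corresponds to a $G$-stable subvariety of a projective space. Its invariant rational functions are meromorphic functions on $X'$, so they lie in $\bC(B)$. By Rosenlicht's theorem $G$ has a dense orbit, which proves iii).

The principal bundle has no proper horizontal subvariety. Any further cover is therefore \'etale over its general fiber, and is a bundle of the same kind over a fibration isogenous to $Y$.
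\end{proof}

\begin{pro}\label{bundle}
In case (B), choose models such that $h:X\to S$ is holomorphic, with fiber $W$. Over a Zariski open set $S^\circ$ we have $X=P^\circ\times^GW$, where $P^\circ$ is a principal bundle under a complex Lie subgroup $G\subset\mathrm{Aut}(W)$. The closure of $P^\circ$ in the relative Douady space of $W\times X$ is a variety of algebraic dimension $0$.
\end{pro}
\begin{proof}
We first show that the terminal fibers of $X'$ are covers of $P$, after enlarging $P$.

The monodromy of $H_1(T)$ along $P$ is trivial, by ii) and semisimplicity. So for general $b\in B$, the fiber $Y_b$ is a cover of $P\times_{\Alb P}\Alb Y_b$. By (K5), the part of $H_1(Y_b)$ invariant under the monodromy over $B$ defines a fixed torus $T'\subset\Alb Y_b$ mapping onto $\Alb P$. Enlarge $P$ so that its map to the present $\Alb P$ lifts to $T'$. Then each $Y_b$ is a cover of the product of $P$ with a torus in $\cT_0$. By Lemma~\ref{terminal}.iii) we may assume $Y=P\times Y'$ with $Y'\in\cT_0$.

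The simple factors of $\mathrm{Pic}^0Y'$ are algebraic, so $\mathrm{Hom}(\Alb P,\mathrm{Pic}^0Y')=0$. Line bundles on $Y$ are thus exterior products. By Lemma~\ref{terminal}.iii), the $s$ extensions restrict on the general $P\times\{y\}$ to elements of a single finite-dimensional space $\mathrm{Ext}^1(I,\cO_P)$, for a fixed nonzero ideal $I$. One enlargement therefore trivializes the principal bundle on every general $P\times\{y\}$. This proves the claim.

It follows that we may take $X'$ to be a product with $P$. The terminal fibers of $X\times_SP$ are then sections, so it is bimeromorphic to $P\times W'$ with $W'\in\cT_0$. Resolve $P\times W'\dto X$ by blow-ups. By Lemma~\ref{terminal}.iii), each center dominating $P$ is generically a product. We obtain a fixed manifold with a family of bimeromorphic morphisms onto the general fibers of $h$. By the rigidity lemma these fibers are all isomorphic to $W$.

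By (K1) there is a variety $P_0$ dominating $S$ whose general point is an isomorphism $W\to X_s$. Choose it of minimal dimension. Then $a(P_0)=0$ by Lemma~\ref{terminal}.i). On a horizontal component of $P_0\times_SP_0$, the automorphism $\gamma=p^{-1}p'$ is constant along terminal fibers, since $\gamma(w)$ is so for each $w\in W$. These fibers dominate $S$. Hence $P_0\cap P_0\gamma$ dominates $S$, and $P_0\gamma=P_0$ by minimality. So $P_0$ is generically a principal bundle under its stabilizer.
\end{proof}

\section{Equivariant deformations along the unipotent radical}\label{s4}

This section is devoted to case (A).

\begin{pro}\label{caseA}
Let $X\in\cT$ be a non-projective K\"ahler manifold satisfying (A). Then $X$ has arbitrarily small deformations $X_t\in\cT$ which satisfy $a(X_t)>a(X)$ or (B). If $X\in\cT_0$, we can take $X_t\in\cT_0$.
\end{pro}

By Lemma~\ref{descent} we may replace $X$ by a Galois cover as in Proposition~\ref{structure}, provided that we work equivariantly under its group $\Gamma$. Choose equivariant K\"ahler models $X\to Y\to B$, and denote both maps to $B$ by $f$. Over an affine open set $B^\circ$ these maps are smooth, and the principal bundle is an open subset $X^\circ\subset X$. We may assume that $B\setminus B^\circ$ and $X\setminus X^\circ$ are simple normal crossing divisors and that $H_1(T)$ has unipotent local monodromy. Write $F$ and $F^\circ$ for the fibers of $X$ and $X^\circ$, and put $g=\dim T$. Both $g$ and $\dim B$ are positive.

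\subsection{A local system of vector fields}
Call a closed $(1,1)$-form on $Y|_{B^\circ}$ \emph{semi-flat} if its restrictions to the fibers are translation invariant. Every closed $(1,1)$-form becomes semi-flat after adding some $i\partial\bar\partial\varphi$.

A semi-flat form is invariant under translation by flat local sections of $H_1(T,\bR)$. Indeed, subtract its average. The result vanishes on the fibers. Its mixed components are closed $1$-forms of pure type on the fibers, hence invariant, hence zero. Its remaining components are then constant on the fibers, hence zero.

Give the $r$ line bundles $L_1,\dots,L_r$ metrics with semi-flat curvature $\Theta=(\Theta_1,\dots,\Theta_r)$. For a flat section $\lambda$ of $H_1(T,\bR)$, the form $i_\lambda\Theta$ is closed. So $\lambda$ lifts locally to a vector field on the $\Gm^r$-bundle preserving the metrics and Chern connections, uniquely up to constant rotations. These lifts form a local system of Lie algebras on $Y|_{B^\circ}$, which is a central extension
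\[0\to\bR^r\to\fn_\bR\to H_1(T,\bR)\to0.\]
It is the Lie algebra of the real Malcev completion of $\pi_1(F^\circ)$. The logarithms of loops define its rational structure. Choosing the lift which is horizontal at the given point defines a smooth splitting $\lambda\mapsto\lambda^h$. Up to normalizing constants,
\begin{equation}\label{split}
\nabla\lambda^h=(\nabla\lambda)^h+i_\lambda\Theta,\qquad[\lambda^h,\mu^h]=\Theta(\lambda,\mu).
\end{equation}
Let $F^0H_1(T)\subset H_1(T,\bC)$ be the space of $(0,1)$-vectors. Its horizontal lift $F^0\fn$ is the kernel of the evaluation map from $\fn_\bC\otimes\cO$ to the holomorphic tangent bundle of the $\Gm^r$-bundle. It is thus a holomorphic subbundle, and it is abelian by~\eqref{split}.

On each $T$, the $\Ga^s$-bundle is a torsor under a commutative Lie group with fundamental group $H_1(T,\bZ)$. The periods of this group lift $H_1(T)$ to vector fields on it. Altogether $\fn_\bC$ acts on $X^\circ$ by holomorphic vertical vector fields. This action is canonical, hence $\Gamma$-equivariant.

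We also need a parallelizable space over $X^\circ$. Complete the $s$ additive classes to a generic basis of $R^1f_*\cO_Y$. After twisting by an ample bundle on $B$, the new classes lift to $Y$. Adding the corresponding $\Ga$-bundles, and shrinking $B^\circ$, gives $X^\natural\to X^\circ$. The additive part of its fiber is the universal vector extension $H_1(T,\bC)/H_1(T,\bZ)$. So this fiber is $\pi_1(F^\circ)\backslash\exp\fn_\bC$, and $\fn_\bC$ acts by right-invariant fields.

The left-invariant fields descend to a frame. They are $\Gm^r$-invariant and affine in the additive coordinates. These properties characterize them, since functions on a universal vector extension which are polynomial in those coordinates are constant. They therefore form a coherent sheaf $\fg$ on $B$. Thus the Maurer--Cartan form
\[\eta:T_{X^\natural/B}\xrightarrow{\ \sim\ }f^*\fg\]
is meromorphic on a compactification of $X^\natural$.

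\subsection{Forms attached to the unipotent radical}
Let $\fu$ be the Lie algebra of the pro-unipotent radical of the Tannaka group of all rational Hodge structures, polarizable or not. It is a limit of Hodge structures of weight $0$. It acts by derivations on the cohomology of compact K\"ahler manifolds and commutes with pullback and pushforward. It kills rational Hodge classes, and it kills a Hodge structure if and only if the latter is semisimple. Fix $u\in\fu^{1,-1}$. It maps $(1,1)$-classes to holomorphic $2$-forms.

The duals of the abelian schemes $A_j$ extend to semi-abelian schemes over $B$, whose invariant $1$-forms give the Hodge subbundle of Deligne's canonical extension~\cite[V.6.7 and Ch.~VI]{FC}. Let $\cQ\to B$ be their product, multiplied by the dual of the constant non-algebraic factor if there is one. Any base change of $\cQ$ to a projective manifold has a compactification which is a projective manifold times that constant torus. Its cohomology is killed by $\fu$.

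Splitting the filtration of $H_1(T,\bR)$ orthogonally for a K\"ahler class gives a flat Hodge isomorphism
\[\iota:H_1(T,\bR)\to\textstyle\bigoplus_jH_1(A_j,\bR)=H^1(\cQ_b,\bR).\]
By (K5) it is induced by a real $(1,1)$-class $c=\sum c_j$ on a K\"ahler compactification of the manifold $Y\times_B\cQ$, where $c_j$ comes from the $j$-th factor. The holomorphic $2$-form $uc$ vanishes on the fibers over $Y$. Contracting it with lifts of tangent vectors of $Y$ gives a $\nabla$-closed holomorphic $1$-form $\vartheta$ on all of $Y$, with values in the invariant $1$-forms of $\cQ$. Put
\[\theta_T=\iota^{-1}\vartheta,\qquad\theta=\theta_T^h.\]
These forms take values in $F^0H_1(T)$ and $F^0\fn$. Restricting $uc$ to $T\times\cQ_b$ shows that
\begin{equation}\label{fibre}
u\alpha=\langle\alpha,\theta_T\rangle|_T\qquad(\alpha\in H^1(T,\bC)).
\end{equation}

\begin{lem}\label{key}
Let $Z\to Y$ be a morphism from a compact K\"ahler manifold. Let $\pi:Z\to R$ be a holomorphic fibration over $B$ with $R$ projective, and $\Phi$ a general fiber, lying over $b\in B$. For $z\in\Phi$ and $v\in T_zZ$, the class $\vartheta(v)\in H^1(\cQ_b,\bC)$ is the slant product of $c$ with an element of $F^0H_1(\Phi)$.
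\end{lem}
\begin{proof}
Compactify $R\times_B\cQ$ to $Q$ as above. Pull $c$ back to a resolution of $Z\times_RQ$, by the meromorphic pullback, which commutes with $u$. Let $e=\dim\Phi$, and let $\omega$ be a K\"ahler form on $Z$. The pushforward of $c\,\omega^e$ to $Q$ is killed by $u$. So the fiber integral of $uc\wedge\omega^e+e\,c\wedge u\omega\wedge\omega^{e-1}$ is an exact holomorphic $2$-form, and it vanishes.

Over a small ball in $R$, integrate this identity along a flat family $\mu$ of $1$-cycles in the fibers of $Q$. With $\psi_\mu=\int_\mu c$ we get
\begin{equation}\label{identity}
\pi_*\bigl(\langle\vartheta,\mu\rangle\wedge\omega^e+e\,\psi_\mu\wedge u\omega\wedge\omega^{e-1}\bigr)=0.
\end{equation}
Forms of type $(e+1,e-1)$ have zero fiber integral. Hence~\eqref{identity} still holds if we add an exact form to $\psi_\mu$, or some $i\partial\bar\partial\varphi$ to $\omega$.

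Suppose that $\mu$ annihilates the image of $H_1(\Phi)$ under $c$. Then $\psi_\mu$ is exact. Since $u$ kills $H^1$ of the fibers of $Q$, the restriction of $\langle\vartheta,\mu\rangle$ to $\Phi$ is $u[\psi_\mu|_\Phi]=0$. This closed form is thus pulled back from the ball, and~\eqref{identity} shows that it is zero. So $\vartheta(v)$ is in the image of $H_1(\Phi,\bC)$. It has type $(1,0)$ and $c$ has type $(1,1)$, so it is in the image of $F^0$.
\end{proof}

Apply the lemma to $Z=Y$, $R=B$ and the product of two choices of $(\cQ,c)$. It shows that $\theta_T$ is independent of these choices. In particular $\theta$ is $\Gamma$-invariant.

\begin{lem}\label{closed}
We have $\nabla\theta=0$ and $[\theta,\theta]=0$.
\end{lem}
\begin{proof}
The second equality holds because $F^0\fn$ is abelian. Let $D$ be the derivation of forms given by contraction with $\theta_T$. By~\eqref{split}, the first equality means $D\Theta=0$. As $u$ kills $c_1(L_i)$ and K\"ahler classes span $H^{1,1}(Y)$, it suffices to prove $u\omega=D\omega$ for a semi-flat representative $\omega$ of a K\"ahler class.

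The translation invariant $(2,0)$-form $\delta=u\omega-D\omega$ vanishes on the fibers, by~\eqref{fibre}. Moreover $f_*\circ D=0$, because $\theta_T$ is a $(1,0)$-form with values in vertical $(0,1)$-vectors. Take $Z=Y$ and $R=B$ in~\eqref{identity}, with $\psi_\mu$ translation invariant, so that $D\psi_\mu=\langle\vartheta,\mu\rangle$. Subtracting $f_*D(\psi_\mu\wedge\omega^g)=0$ gives
\[f_*(\psi_\mu\wedge\delta\wedge\omega^{g-1})=0.\]
The $\psi_\mu$ span $H^1(T)$, so by hard Lefschetz the mixed components of $\delta$ vanish. Thus $\delta$ is pulled back from $B^\circ$. Finally $uf_*(\omega^{g+1})=0=f_*D(\omega^{g+1})$ gives $f_*(\delta\wedge\omega^g)=0$, that is, $\delta=0$.
\end{proof}

\subsection{Regularity along the boundary}

\begin{lem}\label{isogeny}
$T$ is isogenous to $T'\times T''$, where $T'$ has trivial local monodromy and $T''$ is an abelian scheme contained in the radical of each $c_1(L_i|_T)$.
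\end{lem}
\begin{proof}
Let $H_1(T'',\bQ)$ be the sum of the rational isotypic components having some nontrivial local monodromy, and let $T'$ correspond to the others. A flat endomorphism of $H_1(T'',\bC)$ of type $(1,-1)$ has a flat image of pure Hodge type. This image is unitary, so the unipotent local monodromies act trivially on it and on its Galois conjugates. It is therefore zero. Thus all flat endomorphisms are Hodge, and $T''$ is isogenous to a product of abelian schemes $A_j$.

The class of $t_y^*L_i\otimes(-1)^*t_y^*L_i^{-1}$ on $T''$ defines a meromorphic map from $Y$ to the dual abelian scheme. This map factors through $B$. Its linear part along $T$ is twice the pairing $c_1(L_i)$, which gives the last assertion.
\end{proof}

Let $\cV$ be the canonical extension of $\fn_\bC\otimes\cO$ to $X$, and let $E$ be a component of $X\setminus X^\circ$. Near a general point of $E$, evaluation identifies single-valued flat sections with the kernel of the residue on $\cV|_E$. Let $\fn_E$ be the complex span of those which are rational and whose vector field extends holomorphically across $E$. This is a local system of Lie algebras on $E$ minus the other components, and it is stable under conjugation.

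\begin{pro}\label{boundary}
The form $\theta$ is a holomorphic section of $\Omega^1_X\otimes\cV$. Its pullback to each $E$ takes values in $\fn_E\otimes\cO$.
\end{pro}
\begin{proof}
There are a projective manifold $B_1$ dominating $B$, a compactification $X_1$ of $X^\natural\times_BB_1$, and a divisor $E_1\subset X_1$ dominating $E$, such that $E_1$ maps onto a divisor $D_1\subset B_1$ and $X_1\to B_1$ is smooth at the general point of $E_1$. To find them, start with a divisor over $E$ in a compactification of $X^\natural$. If it is vertical, flatten and take a ramified base change. If it is horizontal, multiply by $\bP^1$ and blow up its product with a point.

Canonical extensions commute with pullback. A vertical field whose lift is regular along $E_1$ is regular along $E$. So we may work on $X_1$.

\emph{Step 1: loops which give regular fields.} Choose rational coordinates $(\tau,z)$ on $B_1$ with $D_1=\{\tau=0\}$ generically. For general $b\in D_1$, let $\Delta_b$ be the germ of the curve $z=z(b)$. Choose a rational frame of $\fg$ whose structure constants are regular along $D_1$. Let $m\ge1$ bound the poles of $\eta$ and $\eta^{-1}$ along $E_1$.

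The $3m$-jets of sections $\Delta_b\to X_1$ through general points of $E_1$ form an iterated affine bundle. Compactify it to a K\"ahler manifold $Z$ with holomorphic algebraic reduction $Z\to R$. Let $\Phi$ be a very general fiber and $\Phi^\circ$ a small enough Zariski open subset. Lift a loop in $\Phi^\circ$ to a piecewise smooth loop of actual sections. Evaluating at a small $\tau\ne0$ gives a loop $\gamma$ in a fiber of $X^\natural$. Let $\fn_\Phi$ be the rational span of the elements $\log\gamma$. We claim that
\begin{equation}\label{loops}
\fn_\Phi\subset\fn_E.
\end{equation}

A tangent vector at a jet $\alpha$, with $b$ fixed, is a section of $\alpha^*T_{X_1/B_1}$ modulo $\tau^{3m+1}$. Its image under $\eta$ is well defined in $\tau^{-m}\fg[[\tau]]/\tau^{2m}\fg[[\tau]]$. Let $\fl$ be the preimage in $\tau^{-m}\fg[[\tau]]$ of the space of all these images. Define $\fh\subset\fl$ likewise, using only vectors tangent to $\Phi$. Thus
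\[\fl=\eta(\alpha^*T_{X_1/B_1})\supset\tau^m\fg[[\tau]].\]
Both $\fl$ and $\fh$ are given by meromorphic maps from $Z$ to Grassmannians, so they are constant on $\Phi^\circ$.

For a two-parameter family of sections with jets in $\Phi^\circ$, the Maurer--Cartan equation gives
\[[\eta(\partial_1),\eta(\partial_2)]=\partial_2\eta(\partial_1)-\partial_1\eta(\partial_2)\in\fl.\]
Also $[\fh,\tau^{2m}\fg[[\tau]]]\subset\fl$. Hence $[\fh,\fh]\subset\fl$.

Let $\eta_x\in\fh$, for $0\le x\le1$, be the velocity of the loop of sections. As $\fg$ is two-step nilpotent, the value of $\eta$ on the field $\log\gamma$ along the initial section is
\[\int\eta_x\,dx+\frac12\iint_{x<x'}[\eta_x,\eta_{x'}]\,dx\,dx'\in\fl.\]
So $\log\gamma$ has no pole along this section. By generic topological triviality of $Z\to R$, the same holds along all nearby sections. This proves~\eqref{loops}.

\emph{Step 2: the limit of the fibers.} An isogeny does not change $\fn$, so assume $T=T'\times T''$ as in Lemma~\ref{isogeny}. Take as origin a local section through a general point of $E_1$. The $\Gm^r$-bundle becomes $(L'\times G)/\Gm^r$, where $L'$ is its restriction to $T'$ and $G$ is an algebraic extension of $T''$ by $\Gm^r$.

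Across the general point of $D_1$, the family $T'$ extends smoothly, and the meromorphic bundle $L'$ extends with it. The group $G$ extends to a semi-abelian scheme $\mathcal G$, the identity component of its N\'eron model~\cite[Ch.~10]{BLR}. Put $\cY=(L'\times\mathcal G)/\Gm^r$. By the N\'eron mapping property, the meromorphic map $X_1\dto\cY$ is holomorphic at the general points of the chosen branch of $E_1$.

The periods of $G$ extend to a surjection from the canonical extension of $H_1(G)$ onto $\mathrm{Lie}\,\mathcal G$, and the invariant periods form $H_1(\mathcal G_b)$. The factor $L'$ does not degenerate. So evaluation extends to a surjection from $\cV$ onto the pullback of $T_{\cY/B_1}$. It identifies the central $\cO^r$ with the tangent space to $\Gm^r$. Its kernel therefore extends $F^0\fn$ and maps isomorphically onto the extension of $F^0H_1(T)$. Since $\vartheta$ is holomorphic, so is $\theta$ in codimension $1$, hence everywhere.

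\emph{Step 3: conclusion.} The fiber $\cY_b$ is a principal bundle over a compact torus $T_0$ under an algebraic torus $H$. The group $H_1(H,\bQ)$ is spanned by $\bQ^r$ and the vanishing cycles. By (K4), the image of $\Phi$ in $T_0$ is a subtorus $T_\Phi$. Let $H'\subset H$ be the subtorus with $H_1(H',\bQ)=\fn_\Phi\cap H_1(H,\bQ)$.

A character of $H/H'$ defines a line bundle on $T_0$. The map $\Phi^\circ\to\cY_b$ gives a meromorphic section of its pullback to $\Phi$. The order of this section along a divisor is the value of the character on a small loop, which is zero by the definition of $H'$. So the pullback is trivial. The bundle is then unitary flat on $T_\Phi$, and the section is parallel. Consequently $\fn_\Phi\otimes\bR$ is spanned by $H_1(H',\bR)$ and the horizontal lift of $H_1(T_\Phi,\bR)$. In particular, every element of $F^0H_1(T_\Phi)$ lifts to an element of $\fn_\Phi\otimes\bC$ lying in the limit of $F^0\fn$.

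Let $v$ be tangent to $Z$ at the base point of our loops. Lemma~\ref{key} expresses $\vartheta(v)$ through some $\lambda_0\in F^0H_1(\Phi)$. Lift the image of $\lambda_0$ to such an element $\lambda\in\fn_\Phi\otimes\bC$. A product of a loop in $\Phi^\circ$ and a loop in $\cQ_b$ moves into nearby fibers, where the integral of $c$ is given by $\iota$. Moreover, the images under $\iota$ of vanishing cycles annihilate $H_1(\cQ_b)$. So the invariant $1$-forms $\iota\lambda$ and $\vartheta(v)$ on $\cQ_b$ have the same periods, and they are equal. By Step 2, $\theta(v)=\lambda$. We conclude by~\eqref{loops}, as $Z$ dominates $E$.
\end{proof}

\subsection{Regluing}
Cover $X$ by a finite $\Gamma$-stable family of polydiscs $U_i$, with centers $x_i$, in which the boundary is a union of coordinate hyperplanes. The residues of $\cV$ are nilpotent, so covariant differentiation along the Euler field is bijective on sections vanishing at $x_i$. Hence a closed holomorphic $\cV$-valued $1$-form on $U_i$ has a unique primitive vanishing at $x_i$. By Lemma~\ref{closed} we can define such primitives by
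\[\nabla s_i=\theta,\qquad\nabla s_i'=\tfrac12[s_i,\theta].\]
Then $g_i=\exp(s_i+s'_i)$ satisfies $g_i^{-1}\nabla g_i=\theta$, so $g_{ij}=g_ig_j^{-1}$ is a flat cocycle.

The same existence and uniqueness hold on $E\cap U_i$, both for the kernel of the residue and for the canonical extension of $\fn_E$. By Proposition~\ref{boundary}, $s_i$ and $s'_i$ therefore take values in $\fn_E\otimes\cO$ along $E$. Thus $\log g_{ij}$ and its complex conjugate define holomorphic vector fields on all of $U_i\cap U_j$.

Let $t=\bar u$ vary near $0$ in a finite-dimensional subspace of $\fu^{-1,1}$. The cocycle $\bar g_{ij}$ depends holomorphically on $t$ and is trivial for $t=0$. Regluing slightly smaller polydiscs by the corresponding flows gives a $\Gamma$-equivariant deformation $X_t\to B$.

\begin{proof}[Proof of Proposition~\ref{caseA}]
The gluing maps cover local translations of $T$. So each $\alpha\in H^{1,0}(T)$ defines a holomorphic form on the fiber $F_t$, whose class is $\alpha\pm t\alpha$ by~\eqref{fibre}. Since $t$ preserves sub-Hodge structures and kills simple subquotients, $\Alb F_t$ has the same simple factors as $T$. The general fibers of $F_t\to\Alb F_t$ are deformations of rational manifolds, so they are projective. Hence $X_t\in\cT$, and $X_t\in\cT_0$ if $X\in\cT_0$.

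Let $A=A_1$, a simple quotient of $T$. It suffices to find arbitrarily small $t$ for which there is a dominant meromorphic map $X_t\dto A$ over $B$. If $A$ is abelian this increases the algebraic dimension, and otherwise it gives (B). By~\eqref{fibre}, the component $\theta_A$ of $\theta_T$ vanishes on the fibers, so it is a form on $B^\circ$.

Let $Q$ be the compactification of $A^\vee$ chosen above, and let $M_t$ be the functorial resolution of the main component of $X_t\times_BQ$. The $M_t$ form a smooth family. Let $H'\subset H^2(M_t,\bQ)$ be the kernel of restriction to $F_t\times A_b^\vee$, and let
\[\rho:H'\to H^1(B^\circ,H^1(A^\vee))\]
be the K\"unneth component of the Leray map. Fix a general complete intersection curve $C\subset B$. For classes coming from $Q$, the kernel of $\rho$ is the kernel of restriction over $C\cap B^\circ$. Their image $H$ thus inherits from $H^2(Q)$ a Hodge structure killed by $\fu$. Let $\omega$ be a K\"ahler form on $X_t$ with $\int_{F_t}\omega^d=1$, where $d=\dim F$. Then $\rho(x)=\rho(\mathrm{pr}_{Q*}(x\omega^d))$. So $\rho:H'\to H$ is a surjective morphism of Hodge structures for every $t$.

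The class $c_1$ restricts on the fibers to the rational Poincar\'e class of $A\times A^\vee$, which stays of type $(1,1)$. Choose a rational class $p$ with the same restriction, and put $\varepsilon(t)=\rho(p^{0,2})$, computed on $M_t$. We claim that
\begin{equation}\label{period}
\varepsilon(t)=\varepsilon(0)+\kappa\,\rho(tc_1)
\end{equation}
for a constant $\kappa\ne0$.

By Griffiths' formula, the derivative of $\varepsilon$ is, up to sign, $\rho$ of the contraction of $p^{1,1}$ with the Kodaira--Spencer class. An element of $H^{0,2}$ is determined by its Hodge--Riemann pairings on $Q|_C$ with the holomorphic $2$-forms $\sigma$ on $Q$ vanishing on the fibers. Regard such a $\sigma$ as a $1$-form on $C$ with values in $H^{1,0}(A^\vee)$. Take a partition of unity $\chi_j$ and put $s=\sum\chi_js_{j,A}$, where $s_{j,A}$ is the $A$-component of the primitive for the direction of differentiation. The $A$-component of the gluing cocycle is linear in $t$. So the pairing of the derivative with $\sigma$ is a fixed nonzero multiple of
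\[\int_{X_t|_C}\langle\sigma,\bar\theta_A-\nabla\bar s\rangle\wedge\omega^d=\int_C\langle\sigma,\bar\theta_A\rangle.\]
Stokes' formula applies here because $\langle\sigma,\bar s\rangle$ has only logarithmic growth at the punctures of $C$. By the definition of $\theta_A$, the right side is the pairing of $\sigma$ with $\rho(\bar uc_1)$. This proves~\eqref{period}.

Since $\fu$ kills $H$, the space $H_0=\rho(\fu p)$ is a rational sub-Hodge structure with $H_0^{0,2}=\rho(\fu^{-1,1}c_1)$. Choose the parameter space so that it maps onto $H_0^{0,2}$. The Hodge structure $(H'+\bQ p)/\rho^{-1}(H_0)$ at $t=0$ is killed by $\fu$, hence semisimple. We may therefore choose $p$ with $\varepsilon(0)\in H_0^{0,2}$. The image of $H_0$ in $H_0^{0,2}$ is dense. After adding an element of $\rho^{-1}(H_0)$ to $p$, the equation $\varepsilon(t)=0$ thus has an arbitrarily small solution.

For such $t$, the form $p^{2,0}$ is annihilated by the tangent vectors to $A_b^\vee$, so it is pulled back from $X_t$. Subtract from $p$ the pullback of its restriction to the zero section. The result is a rational $(1,1)$-class. A multiple of it is the class of a line bundle on $M_t$, which defines the required map $X_t\dto\mathrm{Pic}^0(A^\vee)=A$.
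\end{proof}

\section{Fiber bundles over a surface of algebraic dimension \texorpdfstring{$0$}{0}}\label{s5}

Vector bundles of rank $2$ are deformed together with the surface in~\cite{Schrack,Lin3}. Here we treat any structure group, using the minimality provided by Proposition~\ref{bundle}.

\begin{pro}\label{caseB}
A K\"ahler manifold satisfying (B) has arbitrarily small deformations in $\cT_0$.
\end{pro}
\begin{proof}
We use Lemma~\ref{descent} and the notation of Proposition~\ref{bundle}, with $P$ a smooth compactification of $P^\circ$. Take $S$ minimal. It is a K3 surface or a torus, with symplectic form $\sigma$. The set $\Sigma=S\setminus S^\circ$ consists of points and contractible trees of rational curves.

\emph{Step 1: the obstructions.} Let $V$ be a vector bundle on $S^\circ$ extending coherently to $S$. As $\Sigma$ contracts to finitely many normal points, $H^2_c(S^\circ,V)$ is finite-dimensional and sections of $V^\vee$ are meromorphic on $S$. Serre duality then says that a compactly supported $V$-valued $4$-form annihilated by $H^0(S^\circ,V^\vee)$ equals $\sigma\wedge\bar\partial\beta$ for a compactly supported $(0,1)$-form $\beta$.

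The Atiyah algebroid of $P^\circ$ and $\ad P^\circ$ are meromorphic subbundles of $h_*T_X$. A section of $(\ad P^\circ)^\vee$ gives a meromorphic map $P\dto(\mathrm{Lie}\,G)^\vee$. Since $a(P)=0$, it is a constant $G$-invariant functional $\chi$.

Let $\Theta$ be the curvature of a smooth connection of type $(1,0)$ on $P^\circ$. The class of $\chi(\Theta)$ extends to $S$, because $H_1(\Sigma)=0$. It vanishes on $P^\circ$, so on $P$ it lies in the span of the divisor classes. As $H^2(S)\to H^2(P)$ is an injective morphism of rational Hodge structures, the extended class lies in $\NS(S)_\bC$.

\emph{Step 2: a formal deformation.} Choose $0\ne v\in H^{1,1}(S)\cap\NS(S)^\perp$. The classes $v$ and $\bar\sigma$ have representatives with compact support in $S^\circ$. We solve $\sigma_t^2=0$ for a formal series $\sigma_t=\sigma+\sum_{n\ge1}t^n\alpha_n$, where the $\alpha_n$ are closed and compactly supported, $[\alpha_1]=v$, and $[\alpha_n]\in\bC\bar\sigma$ for $n>1$. At each order, a multiple of $\bar\sigma$ cancels the integral of the error. Step 1 with $V=\cO$ then cancels the error by an exact form.

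Next we change the connection by a formal series of compactly supported forms so that its curvature satisfies $\Theta_t\wedge\sigma_t=0$. For any such change and any $\chi$, Stokes' formula gives
\[\int\chi(\Theta_t)\wedge\sigma_t=[\chi(\Theta)]\cdot[\sigma_t-\sigma]=0.\]
So at each order the error is annihilated by all $\chi$, and Step 1 with $V=\ad P^\circ$ cancels it. The equations $d\sigma_t=0$, $\sigma_t^2=0$ and $\Theta_t\wedge\sigma_t=0$ are the integrability conditions for a formal deformation of $P^\circ\to S^\circ$. At each order this deformation is trivial near $\Sigma$.

\emph{Step 3: convergence.} Blow up $S$ and $X$ over $\Sigma$ so that $\Sigma$ becomes a divisor. Twist a locally free extension of the Atiyah algebroid by $-n\Sigma$, with $n\gg0$. The resulting bundle $\mathcal A\subset h_*T_X$ is closed under brackets and maps to $T_S$. Step 2 gives a formal Maurer--Cartan element of its Dolbeault complex, hence a formal arc in the analytic Kuranishi space of this elliptic differential graded Lie algebra~\cite{GM}. By Artin's theorem~\cite{Art}, there is a convergent arc with the same tangent vector. It defines a deformation $X_t\to S_t$ whose general fiber is still $W$.

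Its Kodaira--Spencer class $\xi$ on $S$ contracts with $\sigma$ to $\pm v\ne0$. So the contraction of $\xi$ with some K\"ahler class spans $H^2(S,\cO)$. By Green's criterion~\cite[Proposition 1]{Buc}, $S_t$ is projective for arbitrarily small $t$. The terminal fibers of $X_t$ then lie in copies of $W$, so they are points.
\end{proof}

\section{Algebraic approximations of compact K\"ahler manifolds}\label{s6}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{cor}]
We use Lemma~\ref{descent}.i) throughout. Members of $\cT_0$ never satisfy (B). So Proposition~\ref{caseA} and induction on $\dim X-a(X)$ prove the theorem for them. Proposition~\ref{caseB} then proves it in case (B). The same induction finally proves it in case (A).

If $X$ has no algebraic approximation, then $X\notin\cT_0$, so its terminal fibers have positive dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{four}]
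The maximal rationally connected fibration of $X$ has projective fibers and a base of dimension at most $3$. If the base is in $\cT$, we are done. Otherwise, by the classification of non-algebraic threefolds~\cite[\S1.3]{Lin3}, it is bimeromorphic to $T/\Gamma$, where $T$ is a simple non-algebraic $3$-torus and $\Gamma$ is finite. The proper subvarieties of $T$ are points. By Lemma~\ref{descent} it suffices to approximate equivariantly a morphism $X'\to T$ which is a $\bP^1$-bundle outside a finite set.

Pull back by multiplication by $2$ and enlarge $\Gamma$. The bundle becomes $\bP(V)$ with $\det V$ trivial, and $V$ extends across the finite set, which has codimension $3$, as a reflexive sheaf~\cite{Siu}.

Suppose that $V$ has no subsheaf of rank $1$. Then $V$ is stable for all K\"ahler classes $\omega$, so $c_2(V)\cdot\omega\ge0$ for all of them~\cite{BS}. Thus $c_2(V)$ defines a semi-positive divisor class on the dual torus, and it must vanish. By~\cite{BS}, $V$ then comes from an irreducible unitary representation of the abelian group $\pi_1(T)$, which is absurd. So $V$ has a saturated subsheaf of rank $1$. The quotient has depth at least $2$ and is locally free outside a finite set, so it is a line bundle. Hence $X_0=\bP(V)$ is a $\bP^1$-bundle over $T$ with a section, and $\Gamma$ acts on it by Hartogs' theorem.

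Distinct sections are disjoint, so there are three cases.
\begin{itemize}
\item There are three sections. Then $X_0=T\times\bP^1$, the action is diagonal, and we put $L=\cO$.
\item There are exactly two. Then $X_0=\bP(\cO\oplus L)$, and $\Gamma$ permutes them.
\item There is only one. Its complement is a torsor under a linearized line bundle $L$, given by a class in $H^1(T,L)^\Gamma$.
\end{itemize}
A nonzero class in $\NS(T)$ is nondegenerate, and its signature differs from that of its opposite. So $\Gamma$ always preserves $c_1(L)$. Deform $T$ equivariantly, keeping $c_1(L)$ of type $(1,1)$. The unitary connection with constant curvature deforms $L$ equivariantly, and $h^1(L)$ is constant. Thus $X_0$ deforms equivariantly. This deformation is equivariantly trivial near any invariant finite set of fibers, by averaging as in~\cite[\S2.3]{Lin17}. It therefore induces a deformation of $X'$, which is projective whenever the torus is.

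It remains to make the torus projective. If $c_1(L)=0$, approximate an invariant constant K\"ahler form by a rational invariant form, and take a nearby invariant compatible complex structure. Otherwise note that $\End(T)_\bQ$ is a division algebra acting on $\bQ^6$, hence a field. So the linear part of $\Gamma$ is cyclic. Its centralizer in the symplectic group of $c_1(L)$ is, over $\bR$, either $\mathrm{Sp}_6(\bR)$ or a product of unitary groups. The complex structure lies in a compact maximal torus of this group. By real approximation, an arbitrarily close conjugate lies in a compact maximal torus defined over $\bQ$. The $2$-forms invariant under that torus make up a rational space of $(1,1)$-forms containing a K\"ahler form. The deformed $T$ is thus projective.
\end{proof}

The last example follows Voisin's idea of recording an endomorphism of a torus by means of projective bundles~\cite{Voi06}.

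\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $K_0=\bQ(\beta)$ with $\beta^3=2$, let $K=K_0(i)$, and let $x\mapsto x'$ be the involution of $K/K_0$. Denote by $\tau_0$ the real embedding of $K_0$ and by $\tau,\bar\tau$ the others. The set of embeddings
\[\Psi=\{(\tau_0,-i),(\tau,i),(\bar\tau,i)\}\]
defines a torus $T=\bC^3/\cO_K$. For $a\in K_0$, the alternating form $E_a(x,y)=\mathrm{Tr}_{K/\bQ}(aixy')$ pairs each embedding only with its composite with the involution. It has type $(1,1)$ and is invariant under multiplication by $i$.

The Galois closure of $K$ has group $\mathfrak S_3\times\bZ/2$, and every other pair of embeddings is conjugate to a subset of $\Psi$. So the $E_a$ exhaust $\NS(T)_\bQ$. They all vanish on the coordinate line $(\tau,i)$. Hence $T$ is not projective.

Choose $\langle i\rangle$-linearized line bundles $L_1,L_2$ whose classes are nonzero multiples of $E_1,E_\beta$. Let $M$ be a simply connected projective manifold with a free action of $\langle i\rangle$, and put
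\[X'=\bigl(\bP(\cO\oplus L_1)\times_T\bP(\cO\oplus L_2)\bigr)\times M,\qquad X=X'/\langle i\rangle.\]
The K\"ahler manifold $X$ is fibered over $T/\langle i\rangle$ with general fiber $\bP^1\times\bP^1\times M$.

A small deformation of $X$ gives an equivariant deformation of $X'$, with Albanese torus $T_t$. Both $\bP^1$-bundle structures of $X'$ persist~\cite{Kod2}. The squares of their relative canonical classes are the pullbacks of $c_1(L_1)^2$ and $c_1(L_2)^2$. So $E_1^2$ and $E_\beta^2$ remain Hodge classes on $T_t$. Under Poincar\'e duality they are multiples of $E_1^{-1}$ and $E_\beta^{-1}$. Thus $\beta=E_1^{-1}E_\beta$ acts on $T_t$, as does $i$. Only finitely many complex structures commute with $K$, so $T_t=T$. No small deformation of $X$ is therefore projective.
\end{proof}

\end{document}
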